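\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Sharp growth of $L^q$ dimension]{Sharp growth of $L^q$ dimension under convolution, and $L^p$-improving measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

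\begin{abstract}
Rossi and Shmerkin proved that convolution with a uniformly perfect measure on the line increases $L^q$ dimension. We determine the least possible increase, up to a factor depending only on $q$. We also prove that all uniformly perfect measures, and so all Ahlfors regular measures on the line, are $L^p$-improving, with an exponent of optimal order. The result extends to $\R^d$, where it leads to a geometric characterization of the measures that are $L^p$-improving uniformly over balls. We give applications to measures on curves, and obtain the optimal dependence on the regularity constant in the additive energy bound of Dyatlov and Zahl. The proofs use entropy and Poisson extensions in place of inverse theorems.
\end{abstract}

\maketitle

\section{Introduction}

Write $\PP(\R^d)$ for the set of Borel probability measures on $\R^d$ with compact support. How much smoother does a function or a measure become when it is convolved with a given $\nu\in\PP(\R^d)$? One says that $\nu$ is \emph{$L^p$-improving} if $f\mapsto\nu*f$ is bounded from $L^p$ to $L^2$ for some $p<2$. Christ \cite{Ch} proved this for Cantor--Lebesgue measures, and further classes are treated in \cite{DHR}. Whether it holds for every Ahlfors regular measure of positive exponent on the line is recorded as an open problem in \cite{RS}.

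A weaker form of smoothing is expressed through $L^q$ dimension. Let $\DD_m$ be the family of dyadic cubes of side $2^{-m}$, and for $1<q<\infty$ put
\[
D(\mu,q)=\liminf_{m\to\infty}\frac{-\log\sum_{Q\in\DD_m}\mu(Q)^q}{(q-1)m}.
\]
Here $\log$ has base $2$; we write $\ln$ for the natural logarithm. Let $N\ge2$ and $0<\gamma\le1$. A measure $\nu\in\PP(\R)$ is \emph{$(N,\gamma)$-uniformly perfect} if it is not a point mass and
\[
\nu(B(x,Nr))\ge2^\gamma\nu(B(x,r))\quad\text{whenever }\spt\nu\not\subset B(x,Nr).
\]
Rossi and Shmerkin \cite[Theorem 1.1]{RS} showed that for such $\nu$ the hypothesis $D(\mu,q)\le1-\eta$ implies $D(\mu*\nu,q)>D(\mu,q)+\eps$, for some $\eps=\eps(q,N,\gamma,\eta)>0$. Their proof rests on the inverse theorem of \cite{Sh} and gives no explicit $\eps$. Our first result finds the size of the best $\eps$.

\begin{theorem}\label{thm:dim}
Let $1<q<\infty$, $N\ge2$, $\gamma,\eta\in(0,1]$, and set
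\[
\Phi=\frac{\gamma\,(N^{2\eta}-1)}{N^2\log N}.
\]
\begin{enumerate}
\item[(a)] If $\nu\in\PP(\R)$ is $(N,\gamma)$-uniformly perfect and $\mu\in\PP(\R)$ has $D(\mu,q)\le1-\eta$, then
\[
D(\mu*\nu,q)\ge D(\mu,q)+c\,\Phi/q,
\]
where $c>0$ is an absolute constant.
\item[(b)] If $N\ge28$, there are $\mu,\nu$ as in \textup{(a)} with $D(\mu*\nu,q)\le D(\mu,q)+C_q\Phi$, where $C_q$ depends only on $q$.
\end{enumerate}
\end{theorem}

Thus for fixed $q$ the gain has order $\gamma\eta N^{-2}$ when $\eta\log N\le1$, and order $\gamma N^{-2(1-\eta)}/\log N$ otherwise. We do not determine the best dependence on $q$. Explicit estimates for homogeneous self-similar $\nu$ and $q=2$ appear in \cite{MS}.

The gain is linear in $\eta$ as $\eta\to0$. This reflects a stronger fact, which holds in every dimension. For a unit vector $e$, let $S(x,e,\rho)=\{x':|(x'-x)\cdot e|\le\rho\}$. We call $\nu\in\PP(\R^d)$ \emph{$(N,\gamma)$-non-flat} if there is $r_0>0$ such that
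\begin{equation}\label{eq:nonflat}
\nu\big(B(x,r)\cap S(x,e,r/N)\big)\le2^{-\gamma}\nu(B(x,r))
\end{equation}
for all $x\in\spt\nu$, $0<r\le r_0$ and unit vectors $e$. An $(N,\gamma)$-uniformly perfect measure on $\R$ is $(N,\gamma)$-non-flat.

\begin{theorem}\label{thm:Lp}
There is $c=c(d)>0$ with the following property. If $\nu\in\PP(\R^d)$ is $(N,\gamma)$-non-flat, then convolution with $\nu$ is bounded from $L^p$ to $L^q$ whenever $1<p\le q<\infty$ and
\begin{equation}\label{eq:range}
\frac1p-\frac1q\le\frac{c\,\gamma}{N^2\max(p,p')}.
\end{equation}
Moreover, for all $\mu\in\PP(\R^d)$ and $1<q<\infty$,
\begin{equation}\label{eq:linear}
D(\mu*\nu,q)\ge D(\mu,q)+\frac{c\,\gamma}{qN^2}\,\big(d-D(\mu,q)\big).
\end{equation}
\end{theorem}

In particular, Ahlfors regular measures on the line are $L^p$-improving, which settles the problem mentioned above. The factor $\gamma N^{-2}$ is optimal on the line; see \S\ref{sec:sharp}.

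Khalil \cite[Theorem 1.6]{Kh} extended the theorem of Rossi and Shmerkin to $\R^d$, under a hypothesis of affine non-concentration of the same kind as \eqref{eq:nonflat}. Orponen and Shmerkin \cite{OS} prove $L^2$-flattening for spread-out measures, a class that allows exceptional points and scales and that we do not treat. The conclusions of these results are an unspecified gain in dimension, rather than an $L^p\to L^q$ bound.

If the improvement is required to be uniform over balls, then non-concentration is also necessary. Condition (i) below is a version of the absolute decay condition of \cite{KLW} which does not presuppose doubling.

\begin{theorem}\label{thm:char}
For $\nu\in\PP(\R^d)$ the following are equivalent.
\begin{enumerate}
\item[(i)] There are $C,\alpha,r_0>0$ such that $\nu(B(x,r)\cap S(w,e,\eps r))\le C\eps^\alpha\nu(B(x,2r))$ for all $x\in\spt\nu$, $r\le r_0$, $\eps\in(0,1)$, $w\in\R^d$ and unit vectors $e$.
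\item[(ii)] There are $p\in(1,2)$ and $C,r_0>0$ such that, for all $x\in\spt\nu$, $r\le r_0$ and $f\in L^p$,
\[
\|(\nu|_{B(x,r)})*f\|_2\le C\,\nu(B(x,2r))\,r^{d/2-d/p}\|f\|_p.
\]
\end{enumerate}
If $d=1$, they hold if and only if $\nu$ is uniformly perfect.
\end{theorem}

Recall that $\nu$ is \emph{Ahlfors $\alpha$-regular with constant $A\ge1$} if $A^{-1}r^\alpha\le\nu(B(x,r))\le Ar^\alpha$ for $x\in\spt\nu$ and $0<r\le1$. When such a measure is convolved with itself, our method gives a much larger gain.

\begin{theorem}\label{thm:energy}
Let $\alpha\in(0,d)\setminus\Z$. There is $c=c(\alpha,d)>0$ such that, if $\nu\in\PP(\R^d)$ is Ahlfors $\alpha$-regular with constant $A$, then
\[
D(\nu*\nu,q)\ge\alpha+\frac{c}{q\log(2A)}\qquad(1<q<\infty).
\]
\end{theorem}

The case $q=2$ is a bound on additive energy. On the line, Dyatlov and Zahl \cite{DZ} obtained a gain quasi-polynomial in $1/A$, and showed by example that it cannot in general exceed a multiple of $1/\log A$ \cite[\S6.8.3]{DZ}. Cladek and Tao \cite{CT} obtained $c_\alpha A^{-25}$ on the line and a quasi-polynomial gain in $\R^d$. Forthcoming work of Murphy, reported in \cite{Ty}, gives $c_\alpha/(\log A\log\log\log A)$. Tyrrell \cite{Ty} reached the order $1/\log A$ for the size of the sumset when $\alpha<1$. His dependence on $\alpha$ is explicit, while ours comes from compactness.

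The proofs begin with the duality between norm inequalities and entropy inequalities \cite{AG,CC}. As in Hochman's work \cite{Ho}, entropy is then split among scales. We do this by integrating Fisher information along a semigroup, an idea that goes back to de Bruijn and Stam \cite{St}. We use the Poisson semigroup, for which all logarithmic derivatives are bounded. The errors made at the individual scales are then controlled by the main terms and do not accumulate.

Section \ref{sec:prelim} sets up these tools. Theorems \ref{thm:dim}--\ref{thm:char} are proved in Section \ref{sec:proofs}. Section \ref{sec:classes} gives classes of $L^p$-improving measures, including measures on curves, and Section \ref{sec:energy} contains the proof of Theorem \ref{thm:energy}.

\section{Preliminaries}\label{sec:prelim}

Balls are closed. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$, which may change from line to line. We write $\KL(\cdot|\cdot)$, $I(\cdot\,;\cdot)$ and $h(\cdot)$ for relative entropy, mutual information and differential entropy, all with natural logarithms.

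\subsection{Couplings}

Let $\nu\in\PP(\R^d)$ and let $E\subset\spt\nu$ be a Borel set. Let $f,g\ge0$ be bounded Borel functions of compact support with $\Lambda=\int((\nu|_E)*f)\,g>0$. The associated \emph{coupling over $E$} is the pair of random vectors $(X,Y)$ with law
\[
\Lambda^{-1}\mathbf 1_E(x)f(y)g(x+y)\,d\nu(x)\,dy.
\]
If $E$ is not mentioned, it is $\spt\nu$. We always write $P_X$ for the law of $X$, and
\[
Z=X+Y,\qquad K=I(X;Y)+I(X;Z)+\KL(P_X|\nu).
\]
Since the density above is bounded and compactly supported, $K$, $h(Y)$ and $h(Z)$ are finite.

\begin{lemma}\label{lem:dual}
For $1<p\le q<\infty$,
\[
\ln\frac{\Lambda}{\|f\|_p\|g\|_{q'}}\le-\frac{K}{\max(p,p')}-\Big(\frac1p-\frac1q\Big)h(Z).
\]
\end{lemma}

\begin{proof}
Taking the expectation of the logarithm of the density gives
\[
\ln\Lambda=\E\ln f(Y)+\E\ln g(Z)+h(Y|X)-\KL(P_X|\nu).
\]
By non-negativity of relative entropy, $\E\ln f(Y)\le\ln\|f\|_p-h(Y)/p$ and $\E\ln g(Z)\le\ln\|g\|_{q'}-h(Z)/q'$. Since $h(Y|X)=h(Z|X)$,
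\[
h(Y|X)=\tfrac1p\big(h(Y)-I(X;Y)\big)+\tfrac1{p'}\big(h(Z)-I(X;Z)\big).
\]
Combining these relations proves the lemma.
\end{proof}

\subsection{Poisson extensions}

Let $P(\zeta)=c_d(1+|\zeta|^2)^{-(d+1)/2}$ be the Poisson kernel and $P_t=t^{-d}P(\cdot/t)$. For $\sigma\in\PP(\R^d)$ put $u_\sigma(z,t)=P_t*\sigma(z)$ and $\ell_\sigma=\ln u_\sigma$. The operators $\nabla$ and $\Delta$ act in all $d+1$ variables. The function $u=u_\sigma$ is positive and harmonic, so $\ell=\ell_\sigma$ satisfies
\begin{equation}\label{eq:harnack}
\Delta\ell=-|\nabla\ell|^2,\qquad|\nabla^k\ell|\le C_kt^{-k}\quad(k\ge1),\qquad-d\le t\,\partial_t\ell\le1.
\end{equation}
The last bound is read off from the formula for $P_t$. Locally uniformly in $t$, $u$ is comparable to $(1+|z|)^{-d-1}$. Together with \eqref{eq:harnack}, this justifies the differentiations under the integral sign and the integrations by parts in $z$ below. In particular, $\frac{d^2}{dt^2}\int\Psi\,dz=\int\Delta\Psi\,dz$ for the functions $\Psi$ that occur.

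Let $\|\cdot\|$ be the norm of $\HH=L^2(P(\zeta)\,d\zeta)$, for vector or tensor valued functions. Since $P(\zeta+v)\le C(1+|v|)^{d+1}P(\zeta)$,
\begin{equation}\label{eq:transl}
\|G(\cdot+v)\|\le C(1+|v|)^{(d+1)/2}\|G\|.
\end{equation}
Define $F^\sigma_{z,t}\in\HH$ by
\[
F^\sigma_{z,t}(\zeta)=t\,(\nabla\ell_\sigma)(z+t\zeta,t).
\]
We write $F^Y$ when $\sigma$ is the law of $Y$, and so on. For a coupling, put
\[
W(t)=\E\|F^Z_{Z,t}-F^Y_{Y,t}\|^2.
\]

\begin{lemma}\label{lem:fisher}
For $\sigma,\sigma'\in\PP(\R^d)$,
\[
\int_0^\infty\!\!\int\|F^\sigma_{z,t}-F^{\sigma'}_{z,t}\|^2\,d\sigma(z)\,\frac{dt}t\le\KL(\sigma|\sigma').
\]
For every coupling, $\int_0^\infty W(t)\,dt/t\le2K$.
\end{lemma}

\begin{proof}
Let $u=u_\sigma$, $v=u_{\sigma'}$ and $\varphi(t)=\int u\ln(u/v)\,dz$. We may assume that $\KL(\sigma|\sigma')$ is finite. By the data processing inequality, $0\le\varphi\le\KL(\sigma|\sigma')$. By harmonicity, $\Delta(u\ln(u/v))=u|\nabla\ln(u/v)|^2$, so the inner integral in the statement equals $t^2\varphi''(t)$. Being convex and bounded, $\varphi$ is non-increasing. Hence
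\[
\int_s^T(t-s)\varphi''(t)\,dt=(T-s)\varphi'(T)-\varphi(T)+\varphi(s)\le\KL(\sigma|\sigma').
\]
Let $s\to0$ and $T\to\infty$ to get the first claim.

Apply it to the conditional law of $Y$ given $X=x$ and the law of $Y$, and average over $x$. Do the same for $Z$. The resulting bounds are $I(X;Y)$ and $I(X;Z)$. Since $F^{Z|X=x}_{x+y,t}=F^{Y|X=x}_{y,t}$, the second claim follows from the triangle inequality.
\end{proof}

From now until the end of Section \ref{sec:proofs}, $u$, $\ell$ and $F$ without further decoration refer to the law of $Z$. With $D$ denoting the derivative in $\zeta$, set
\[
a(z,t)=\|DF_{z,t}\|,\qquad b(z,t)=\|D^2F_{z,t}\|.
\]
Both are at most $C$, and by \eqref{eq:transl}
\begin{equation}\label{eq:slow}
a(z',t)\le Ca(z,t)\quad\text{if }|z-z'|\le t.
\end{equation}
Their mean squares are
\begin{align*}
\fa(t)&=\E\,a(Z,t)^2=t^4\int u\,|\nabla\nabla_z\ell|^2\,dz,\\
\fb(t)&=\E\,b(Z,t)^2=t^6\int u\,|\nabla\nabla_z^2\ell|^2\,dz.
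\end{align*}

\begin{lemma}\label{lem:square}
We have
\[
-h(Z)\le C+C\int_0^1\fa\,\frac{dt}t,\qquad\int_s^1\fb\,\frac{dt}t\le C+C\int_s^1\fa\,\frac{dt}t\quad(0<s<1).
\]
\end{lemma}

\begin{proof}
Let $J_1(t)=\int u|\nabla_z\ell|^2dz$ and $J_2(t)=\int u\ell_t^2\,dz$, where subscripts on $\ell$ and $u$ denote partial derivatives. The function $\varphi(t)=\int u\ln u\,dz$ satisfies $\varphi''=J_1+J_2\le Ct^{-2}$. It is convex and equals $-d\ln t+O(1)$ as $t\to\infty$, so $\varphi'(t)\to0$ and therefore $-\varphi'(1)\le C$. Also $\varphi(1)\le C$, because $u(\cdot,1)\le c_d$. Taylor's formula gives
\[
\varphi(s)\le C+\int_s^1t(J_1+J_2)\,dt.
\]
As $Z$ has a bounded, compactly supported density, $\varphi(s)\to-h(Z)$ as $s\to0$ by dominated convergence.

In what follows, all boundary terms at $t=s$ and $t=1$ are bounded by $C$, by \eqref{eq:harnack}. Since $u$ and $u_i=\partial_{z_i}u$ are harmonic, $\Delta(u_i^2/u)=2u|\nabla\ell_i|^2$. Thus $J_1''=2t^{-4}\fa$. Multiplying by $t^3$ and integrating by parts twice,
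\[
\int_s^1tJ_1\,dt\le C+\frac13\int_s^1\fa\,\frac{dt}t.
\]
Next, using $u_{tt}=-\Delta_zu$,
\[
J_2'=\int(2\ell_tu_{tt}-u\ell_t^3)\,dz=\int u\,(2\nabla_z\ell\cdot\nabla_z\ell_t-\ell_t^3)\,dz.
\]
Since $t\ell_t\le1$, this gives $(t^2J_2)'\ge tJ_2-tJ_1-\fa/t$. Integrating over $(s,1)$ bounds $\int_s^1tJ_2\,dt$, and the first claim follows.

For the second, let $w=\ell_{ij}$ be a second derivative in $z$. Differentiating the equation in \eqref{eq:harnack} gives $\Delta w+2\nabla\ell\cdot\nabla w=-2\nabla\ell_i\cdot\nabla\ell_j$, and hence
\[
\Delta(uw^2)=2u|\nabla w|^2-4uw\,\nabla\ell_i\cdot\nabla\ell_j.
\]
So $T(t)=\int u|\nabla_z^2\ell|^2dz$ satisfies $2\fb\le t^6T''+C\fa$. Divide by $t$, integrate by parts twice, and use $t^4T\le\fa$.
\end{proof}

For $j\ge0$ and $t\ge\sqrt d\,2^{-j}$, define
\[
a_j(z,t)=\big(a(z,t)-C_12^{-j}t^{-1}b(z,t)\big)_+,
\]
where $C_1=C_1(d)$ is given by the next lemma.

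\begin{lemma}\label{lem:shift}
If $C_1$ is large enough, then for all $z$ and $t\ge\sqrt d\,2^{-j}$ there is a unit vector $e$ such that
\[
\|F_{z+\xi,t}-F_{z,t}\|\ge c\,t^{-1}|\xi\cdot e|\,a_j(z,t)\quad\text{for all }|\xi|\le\sqrt d\,2^{-j}.
\]
\end{lemma}

\begin{proof}
Write $G=F_{z,t}$, $\delta=\sqrt d\,2^{-j}/t\le1$ and $v=\xi/t$, so that $F_{z+\xi,t}=G(\cdot+v)$ and $|v|\le\delta$. Fix a real Schwartz function $\psi$ with $\int\psi=1$ such that $\widehat\psi(k)=\int\psi(y)e^{-ik\cdot y}dy$ is supported in $B(0,1)$. Let $\psi_\delta=\delta^{-d}\psi(\cdot/\delta)$. Define $\chi$ by
\[
\widehat\chi(k)=\widehat\psi(k)\,\frac{ik\cdot v/\delta}{e^{ik\cdot v/\delta}-1}.
\]
As $|v/\delta|\le1$, the Schwartz seminorms of $\chi$ are bounded independently of $v$ and $\delta$. Comparing Fourier transforms,
\[
(\psi_\delta*DG)v=\chi_\delta*\big(G(\cdot+v)-G\big).
\]
Hence $\|(\psi_\delta*DG)v\|\le C\|G(\cdot+v)-G\|$ by \eqref{eq:transl}. Also by \eqref{eq:transl}, $\|DG-\psi_\delta*DG\|\le C\delta\|D^2G\|$. So the non-negative quadratic form $v\mapsto\|(\psi_\delta*DG)v\|^2$ has trace at least $a_j(z,t)^2$. Take $e$ to be an eigenvector for its largest eigenvalue.
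\end{proof}

\subsection{Discretizations}\label{sec:grid}

For $\mu\in\PP(\R^d)$ let $\mu_m=2^{dm}\sum_{Q\in\DD_m}\mu(Q)\mathbf 1_Q$; we identify densities with measures. For a probability density $f$ put $R_m(f)=dm-q'\log\|f\|_q$. Then $D(\mu,q)=\liminf R_m(\mu_m)/m$. Moving mass by a distance $O(2^{-m})$ changes $R_m(\mu_m)$ by a bounded amount, since each cube exchanges mass with a bounded number of others. We write $H_m(Z)$ for the Shannon entropy, in bits, of the cube of $\DD_m$ containing $Z$.

We also need a random grid. Given a coupling, let $\tau$ be uniform on $[0,1)^d$ and independent of $(X,Y)$. For $j\ge0$, let $Q_j(x)$ be the cube of $\tau+\DD_j$ containing $x$. Call $x$ \emph{$j$-central} if $B(x,2^{-j-2})\subset Q_j(x)$. For every $x$, this has probability $2^{-d}$.

Let $\lambda$ be the conditional law of $X$ given $Y$, and let $\lambda_Q,\nu_Q$ denote normalized restrictions to $Q$. For $k\ge j$ and $Q=Q_j(X)$, let $\kappa_{j,k}$ be the relative entropy of $\lambda_Q$ with respect to $\nu_Q$, computed on the partition $\tau+\DD_k$. By the chain rule, $\sum_{j\ge0}\E\kappa_{j,j+1}\le\E\KL(\lambda|\nu)\le K$. More generally,
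\begin{equation}\label{eq:chain}
\sum_{j\ge0}\E\kappa_{j,j+n}\le nK.
\end{equation}
Relative entropy dominates the squared Hellinger distance. So if $U$ is a union of cubes of $\tau+\DD_k$, then $(\lambda_Q(U)^{1/2}-\nu_Q(U)^{1/2})^2\le\kappa_{j,k}$, and
\begin{equation}\label{eq:hell}
\nu_Q(U)\le2\lambda_Q(U)+2\kappa_{j,k},\qquad\lambda_Q(U)\le2\nu_Q(U)+2\kappa_{j,k}.
\end{equation}

\section{Growth of $L^q$ dimension under convolution}\label{sec:proofs}

\subsection{Entropy estimates}

Theorems \ref{thm:dim}--\ref{thm:char} will be deduced from two lower bounds for the entropy of $Z$. Both come from an estimate at a single scale. Put
\[
\pi_{j,\rho}(x)=\inf_{|e|=1}\nu_{Q_j(x)}\big(\R^d\setminus S(x,e,\rho)\big).
\]

\begin{lemma}\label{lem:key}
Let $k\ge j\ge0$, $t\ge\sqrt d\,2^{-j}$ and $\rho\ge2\sqrt d\,2^{-k}$. For every coupling,
\[
\E\big[\pi_{j,\rho}(X)\,a_j(Z,t)^2\big]\le C(t/\rho)^2W(t)+C\,\E\kappa_{j,k}.
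\]
\end{lemma}

\begin{proof}
Condition on $\tau$, on $Y=y$ and on $Q_j(X)=Q$, so that $X$ has law $\lambda_Q$. For $x\in Q$, let $e$ be given by Lemma \ref{lem:shift} at $z=x+y$. Let $U$ be the union of the subcubes of $Q$ of level $k$ that are not contained in $S(x,e,\rho)$. Then $|(x'-x)\cdot e|\ge\rho/2$ for $x'\in U$, and $\pi_{j,\rho}(x)\le2\lambda_Q(U)+2\kappa_{j,k}$ by \eqref{eq:hell}. As $a_j\le C$, we obtain
\[
\pi_{j,\rho}(x)\,a_j(x+y,t)^2\le C(t/\rho)^2\int\|F_{x'+y,t}-F_{x+y,t}\|^2\,d\lambda_Q(x')+C\kappa_{j,k}.
\]
The integrand is at most $2\|F_{x'+y,t}-F^Y_{y,t}\|^2+2\|F_{x+y,t}-F^Y_{y,t}\|^2$. After averaging over $x$ and removing the conditioning, the integral is therefore at most $4W(t)$.
\end{proof}

\begin{proposition}\label{prop:A}
There is $\theta=\theta(d)>0$ for which the following holds. Suppose that \eqref{eq:nonflat} holds for all unit vectors $e$, and for all $x\in E$ and $r\le1$ such that $\nu(B(x,r))\ge\theta\nu(B(x,10dr))$. Then every coupling over $E$ satisfies
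\begin{equation}\label{eq:A}
-h(Z)\le C+CN^2\gamma^{-1}K,
\end{equation}
and $\|(\nu|_E)*f\|_q\le C\|f\|_p$ in the range \eqref{eq:range}.
\end{proposition}

\begin{proof}
Let $n_0$ be the least integer with $\sqrt d\,2^{-n_0}\le1/(40d)$, and let $n=n_0+1+\lceil\log N\rceil$. Fix $j\ge0$ and $t\ge\sqrt d\,2^{-j}$. Call $x$ \emph{light} if $\nu(Q_{j+n_0}(x))<\theta\nu(Q_j(x))$. In a cube $Q$ of level $j$, the light points have $\nu_Q$-measure at most $2^{n_0d}\theta$. By \eqref{eq:hell}, \eqref{eq:slow} and $a\le C$,
\[
\E\big[a(Z,t)^2\mathbf 1_{X\text{ light}}\big]\le C\theta\,\fa(t)+C\,\E\kappa_{j,j+n}.
\]
Fix $\theta$ so that $C\theta\le2^{-d-1}$. Call $x$ \emph{good} if it is $j$-central and not light. Then
\begin{equation}\label{eq:good}
\E\big[a(Z,t)^2\mathbf 1_{X\text{ good}}\big]\ge2^{-d-1}\fa(t)-C\,\E\kappa_{j,j+n}.
\end{equation}
Let $r=2^{-j}/(40d)$ and $\rho=r/N$. If $x\in E$ is good, then
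\[
\nu(B(x,r))\ge\nu(Q_{j+n_0}(x))\ge\theta\nu(Q_j(x))\ge\theta\nu(B(x,10dr)).
\]
So \eqref{eq:nonflat} applies, and $\pi_{j,\rho}(x)\ge\theta(1-2^{-\gamma})\ge\theta\gamma/2$.

Let $\delta\in(0,1)$ be a constant to be chosen. Given $t\le1$, take $j=j(t)$ with $\delta t/2<\sqrt d\,2^{-j}\le\delta t$. Then $a^2\le2a_j^2+C\delta^2b^2$. Combining \eqref{eq:good} with Lemma \ref{lem:key} for $k=j+n$,
\[
\fa(t)\le C\delta^2\fb(t)+C\gamma^{-1}\big(N^2\delta^{-2}W(t)+\E\kappa_{j(t),j(t)+n}\big).
\]
Integrate against $dt/t$ over $(s,1)$. By Lemmas \ref{lem:fisher} and \ref{lem:square} and by \eqref{eq:chain},
\[
\int_s^1\fa\,\frac{dt}t\le C+C\delta^2\int_s^1\fa\,\frac{dt}t+C\gamma^{-1}(N^2\delta^{-2}+n)K.
\]
The integral is finite. Choose $\delta=\delta(d)$ with $C\delta^2\le1/2$, absorb, and let $s\to0$. Now \eqref{eq:A} follows from Lemma \ref{lem:square}.

In the range \eqref{eq:range}, Lemma \ref{lem:dual} and \eqref{eq:A} give $\int((\nu|_E)*f)g\le C\|f\|_p\|g\|_{q'}$ for bounded, compactly supported $f,g\ge0$. This implies the norm bound.
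\end{proof}

On the line, the factor $N^2$ can be reduced if we ask for less than full entropy.

\begin{proposition}\label{prop:B}
Let $\nu\in\PP(\R)$ be $(N,\gamma)$-non-flat with $r_0=1$, and let $n=\lceil\log N\rceil$. There is an absolute constant $C_2>0$ such that, for every coupling and all integers $m\ge1$ and $1\le l\le n$,
\[
H_m(Z)\ge\frac{l-C_2}{n}\,m-C4^l\gamma^{-1}K-Cn.
\]
\end{proposition}

\begin{proof}
For $x\in\spt\nu$, $z\in\R$ and $j\ge0$, define
\[
p_j(x)=1-\frac{\nu(B(x,2^{-j-3}))}{\nu(B(x,2^{-j-2}))},\qquad G_j(z)=\int_{2^{-j}}^{2^{l-j}}a_j(z,t)^2\,\frac{2^{l-j}}t\,\frac{dt}t.
\]
If $x$ is $j$-central, then $\pi_{j,2^{-j-3}}(x)\ge p_j(x)$. So Lemma \ref{lem:key} gives
\[
\E[p_j(X)a_j(Z,t)^2]\le C4^jt^2W(t)+C\,\E\kappa_{j,j+4}\qquad(t\ge2^{-j}).
\]
For each $t$, the sum of $2^jt$ over those $j$ with $2^jt\le2^l$ is at most $2^{l+1}$. By Lemma \ref{lem:fisher} and \eqref{eq:chain}, it follows that
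\begin{equation}\label{eq:pG}
\sum_j\E[p_j(X)G_j(Z)]\le C4^lK.
\end{equation}

The next two steps concern fixed $x$ and $z$. Put $L_j=\log u(z,2^{-j})$. Then $L_0\le0$, and $L_{j+1}-L_j\le1$ by \eqref{eq:harnack}. We claim that
\begin{equation}\label{eq:window}
L_j-L_{j-l'}\le C+CG_j(z)\qquad(0\le l'\le\min(l,j)).
\end{equation}
For $|\zeta|\le1$ let $\varphi(t)=\ell(z+t\zeta,t)$. Then $|\varphi(t)-\ell(z,t)|\le C$ and $|t\varphi'(t)|\le C$. Since $\Delta\ell\le0$,
\[
\varphi''\le(\zeta^2-1)\ell_{zz}+2\zeta\ell_{zt}\le3|\nabla\ell_z|.
\]
For $t_0<t_1$, integration by parts gives $\varphi(t_0)-\varphi(t_1)\le C+\int_{t_0}^{t_1}t\varphi''\,dt$. Averaging over $\zeta\in[-1,1]$ and using Cauchy--Schwarz,
\[
L_j-L_{j-l'}\le C+C\int_{2^{-j}}^{2^{l-j}}a(z,t)\,\frac{dt}t.
\]
Finally, $a\le a_j+C2^{-j}/t$ and $a_j\le a_j^2\,2^{l-j}/t+t/2^{l-j}$. This proves \eqref{eq:window}.

Now we choose the scales at which \eqref{eq:window} is used. Over any $n$ consecutive indices, $\prod(1-p_j(x))\le2^{-\gamma}$, and so $\sum p_j(x)\ge\gamma/2$. Place half-open intervals of lengths $2p_j(x)/\gamma$, $1\le j\le m$, end to end. Select $j$ if its interval meets a uniformly random translate of $\Z$. Every block of $n$ consecutive indices contains a selected one, and $j$ is selected with probability at most $2p_j(x)/\gamma$. Hence there is a set $J\subset\{1,\dots,m\}$ which meets every such block and satisfies
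\[
\sum_{j\in J}G_j(z)\le2\gamma^{-1}\sum_jp_j(x)G_j(z).
\]
Pass to a minimal subset $j_1<\dots<j_r$ of $J$ that meets every block, and put $j_0=0$. The gaps $d_i=j_i-j_{i-1}$ and $m-j_r$ are at most $n$. By minimality $j_{i+1}-j_{i-1}>n$, so $r\le2m/n+2$. By \eqref{eq:window} with $l'=\min(l,d_i)$,
\[
L_{j_i}-L_{j_{i-1}}\le(d_i-l)_++C+CG_{j_i}(z)\le d_i(1-l/n)+C+CG_{j_i}(z).
\]
Summing over $i$,
\[
\log u(z,2^{-m})\le m\Big(1-\frac{l-C_2}n\Big)+C\gamma^{-1}\sum_jp_j(x)G_j(z)+Cn.
\]

Evaluate this at $(x,z)=(X,Z)$ and take expectations. If $z\in Q\in\DD_m$, then $u(z,2^{-m})\ge c2^m\,\mathbb P(Z\in Q)$. So the expectation of the left side is at least $m-H_m(Z)-C$. An application of \eqref{eq:pG} ends the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:dim}(a), \ref{thm:Lp} and \ref{thm:char}}

The following lemma converts entropy bounds into dimension bounds.

\begin{lemma}\label{lem:convert}
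Let $\nu\in\PP(\R^d)$. Suppose there are $s,B,B'\ge0$ such that $H_m(Z)\ge sm-BK-B'$ for all couplings and all $m$. Then, for every $\mu\in\PP(\R^d)$,
\[
D(\mu*\nu,q)-D(\mu,q)\ge\frac{s-D(\mu,q)}{1+qB}.
\]
\end{lemma}

\begin{proof}
Use the coupling with $f=\mu_m$ and $g=G^{q-1}$, where $G=(\mu_m*\nu)_m$. Then $\Lambda=\|G\|_q^q$, and Lemma \ref{lem:dual} with $p=q$ gives
\begin{equation}\label{eq:KR}
K\le\max(q,q')\ln\big(\|f\|_q/\|G\|_q\big)\le q\big(R_m(G)-R_m(f)\big).
\end{equation}
The variable $Z$ gives each cube of $\DD_m$ the same mass as the density $G^q/\Lambda$. Hence $\E\,G(Z)^{1-q}=1/\Lambda$, and Jensen's inequality gives $\E\log G(Z)^{q-1}\ge\log\Lambda$. Therefore
\[
H_m(Z)=dm-\E\log\big(G(Z)^q/\Lambda\big)\le dm-(q'-1)\log\Lambda=R_m(G).
\]
Together with the hypothesis, these bounds yield $(1+qB)R_m(G)\ge qB\,R_m(\mu_m)+sm-B'$. Since $R_m(G)=R_m((\mu*\nu)_m)+O(1)$, it remains to divide by $m$ and take the lower limit.
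\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
After a dilation we may assume that $r_0=1$. The norm bound is then part of Proposition \ref{prop:A}. Since $H_m(Z)\ge dm+h(Z)/\ln2$, \eqref{eq:A} allows us to apply Lemma \ref{lem:convert} with $s=d$ and $B=CN^2/\gamma$. This gives \eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}\textup{(a)}]
Again assume that $r_0=1$, and let $n=\lceil\log N\rceil$. If $\eta n<C_2+1$, then $N^{2\eta}-1\le C\eta\log N$, and the claim follows from \eqref{eq:linear}. Otherwise $l=\lceil(1-\eta)n+C_2+1\rceil$ is at most $n$, and $4^l\le CN^{2-2\eta}$. By Proposition \ref{prop:B}, Lemma \ref{lem:convert} applies with $s=1-\eta+1/n$ and $B=CN^{2-2\eta}/\gamma$. The gain is at least $c\gamma N^{2\eta-2}/(qn)\ge c\Phi/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
In this proof, constants may depend on those in (i) and (ii). Assume (i). Given $B(x,r)$, dilate so that $r=10d$. We apply Proposition \ref{prop:A} to the normalized restriction of $\nu$ to $B(x,2r)$, with $E=B(x,r)\cap\spt\nu$. If $x'\in E$ and $\rho\le1$, then $B(x',10d\rho)\subset B(x,2r)$. If in addition $\nu(B(x',\rho))\ge\theta\nu(B(x',10d\rho))$, then (i) gives \eqref{eq:nonflat} for $B(x',\rho)$ with $\gamma=1$, provided $CN^{-\alpha}\le\theta/2$. The proposition now yields (ii).

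Assume (ii), and dilate so that $r=1$. The set $T=B(x,1)\cap S(w,e,\eps)$ lies in a translate $x_0+V$ of a box $V$ centered at $0$ with sides $2\eps,2,\dots,2$. We have $(\nu|_{B(x,1)})*\mathbf 1_{2V}\ge\nu(T)$ on $x_0+V$. Hence $\nu(T)\le C\eps^{1/p-1/2}\nu(B(x,2))$, which is (i).

Let $d=1$. Iterating uniform perfectness shows that, for some $r_0>0$ and $\alpha=\gamma/\log N$,
\begin{equation}\label{eq:decay}
\nu(B(w,\rho))\le2(\rho/r)^\alpha\nu(B(w,r))\qquad(w\in\R,\ \rho\le r\le r_0).
\end{equation}
This implies (i). Conversely, (i) gives $\nu(B(x,Nr))\ge2\nu(B(x,r))$ for all $x\in\spt\nu$ and small $r$, if $N$ is large. Increasing $N$ makes the requirement vacuous for the remaining $r$. Replacing $N$ by $2N+1$ takes care of centers outside the support, as in \cite[\S3.1]{RS}.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:dim}\textup{(b)}]
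Let $b=\lfloor N/7\rfloor\ge4$ and $\vartheta=1-2^{-\gamma}\le\min(\gamma,1/2)$. Let $\nu$ be the law of $\sum_{i\ge1}\omega_ib^{-i}$, where the $\omega_i$ are independent with law $\beta=(1-\vartheta)\delta_0+\vartheta\delta_1$.

To check uniform perfectness, suppose that $\nu(B(x,r))>0$. Take the smallest cylinder set of $\spt\nu$ containing $B(x,r)\cap\spt\nu$, and let $k$ be its level. The ball meets both children of this cylinder, so $2r\ge b^{-k-1}/2$. If $k=0$, then $\spt\nu\subset B(x,Nr)$. Otherwise the parent cylinder has diameter at most $\frac32b^{-k}\le6br$. It therefore lies in $B(x,Nr)$, and its mass is at least $2^\gamma\nu(B(x,r))$. So $\nu$ is $(N,\gamma)$-uniformly perfect.

For an integer $1\le M\le b/2$, let $w$ be the probability vector on $\Z$ proportional to $\min(i,M+1-i)_+$. For $y,y'\ge0$ not both zero, convexity gives
\begin{align*}
(1-\vartheta)y^q+\vartheta y'^q-((1-\vartheta)y+\vartheta y')^q&\le\vartheta\big(y'^q-y^q-qy^{q-1}(y'-y)\big)\\
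&\le C_q\vartheta(y-y')^2\max(y,y')^{q-2}.
\end{align*}
Summing this with $(y,y')=(w_i,w_{i-1})$ shows that $\|w*\beta\|_q^q\ge(1-C_q\gamma M^{-2})\|w\|_q^q$. Also $\|w*\beta\|_q\ge\|w\|_q/2$. Writing $s(w)=-q'\log_b\|w\|_q$, we conclude that
\[
s(w)\le\log_bM,\qquad s(w*\beta)-s(w)\le\frac{C_q\gamma}{M^2\log b}.
\]

Fix $\kappa\in(0,1]$ and integers $n_k$ with $n_{k+1}/n_k\to\infty$. Let $\mu$ be the law of $\sum\xi_ib^{-i}$ with independent digits $\xi_i$. We give $\xi_i$ the law $w$ if $i\in\bigcup_k((1-\kappa)n_k,n_k]$, and the uniform law on $\{0,\dots,b-1\}$ otherwise. Computing with $b$-adic intervals,
\[
D(\mu,q)=1-\kappa(1-s(w)).
\]
Split $\sum_{i\le n_k}(\xi_i+\omega_i)b^{-i}$ into two independent parts at $i=\lfloor(1-\kappa)n_k\rfloor$. The first takes at most $2b^{(1-\kappa)n_k}$ values. In the second there are no carries, and the digits have law $w*\beta$. The R\'enyi entropy of order $q$ of an independent sum is at most the sum of the entropies. So $D(\mu*\nu,q)\le1-\kappa+\kappa s(w*\beta)$, and
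\[
D(\mu*\nu,q)-D(\mu,q)\le\frac{C_q\kappa\gamma}{M^2\log b}.
\]
If $b^\eta\ge2$, take $\kappa=1$ and $M=\lfloor b^{1-\eta}\rfloor$. If $b^\eta<2$, take $\kappa=\eta\log b$ and $M=\lfloor b/2\rfloor$. In both cases $D(\mu,q)\le1-\eta$, and the last bound is at most $C_q\Phi$.
\end{proof}

The same $\nu$ shows that \eqref{eq:range} has the right order. Suppose that it maps $L^p$ to $L^q$ with $p<q$, and let $\upsilon=q'(1/p-1/q)$. By H\"older's inequality, $\|\nu*\mu_m\|_q\le C_\nu\|\mu_m\|_q^{1-\upsilon}$. Hence $D(\mu*\nu,q)-D(\mu,q)\ge\upsilon(1-D(\mu,q))$. Taking the example with $\eta=1/\log N$ gives $1/p-1/q\le C_q\gamma N^{-2}$.

\subsection{Repeated convolutions}

Let $D(\mu,\infty)$ be the supremum of the Frostman exponents of $\mu$. The convergence proved in \cite[\S3.3]{RS} is in fact exponentially fast.

\begin{corollary}
If $\nu_1,\dots,\nu_{2n}\in\PP(\R^d)$ are $(N,\gamma)$-non-flat, then
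\[
d-D(\nu_1*\dots*\nu_{2n},\infty)\le d\,(1-c\gamma N^{-2})^n.
\]
\end{corollary}

\begin{proof}
Iterate \eqref{eq:linear} with $q=2$ for each half of the product. Then use the inequality $2D(\mu*\mu',\infty)\ge D(\mu,2)+D(\mu',2)$, which follows from Cauchy--Schwarz.
\end{proof}

\section{Classes of $L^p$-improving measures}\label{sec:classes}

\subsection{Measures on the line}

An Ahlfors $\alpha$-regular measure on $\R$ with $\alpha>0$ and constant $A$ is $((2A^2)^{1/\alpha},1)$-non-flat. It is shown in \cite[\S4]{RS} that doubling measures with uniformly perfect support are uniformly perfect. The same is shown there for Bernoulli and Gibbs measures on self-conformal sets that are not singletons, with no separation condition. Theorem \ref{thm:Lp} therefore gives the following.

\begin{corollary}
Apart from point masses, all these measures are $L^p$-improving.
\end{corollary}

\subsection{Measures on curves}

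A measure on a smooth curve in $\R^d$, $d\ge2$, never satisfies \eqref{eq:nonflat}. Nevertheless, $L^2$-flattening was proved by Algom and Khalil \cite{AK} for self-similar measures on non-degenerate curves, and by Algom and Orponen \cite{AO} for uniformly perfect measures on strictly convex planar graphs. We obtain the stronger $L^p$-improving property, for uniformly perfect measures and in every dimension.

\begin{theorem}
Let $d\ge2$, let $I$ be an open interval, and let $\Gamma\colon I\to\R^d$ be a $C^d$ curve with $\det(\Gamma',\dots,\Gamma^{(d)})\ne0$ everywhere. If $\nu$ is uniformly perfect and $\spt\nu\subset I$, then the push-forward $\Gamma\nu$ is $L^p$-improving.
\end{theorem}

\begin{proof}
Here constants may depend on $\nu$ and $\Gamma$. Let $\nu^d$ be the $d$-fold product measure. We first claim that there are $\eps_0>0$ and $p_0<2$ such that, whenever $\Psi-\mathrm{id}$ is $\eps_0$-Lipschitz on $\R^d$, convolution with $\Psi\nu^d$ has $L^{p_0}\to L^2$ norm at most $C$.

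Let $\eps_0\le1/2$, $x=\Psi(s)$ and $r\le r_0$. If $\Psi(s')\in B(x,r)\cap S(x,e,\eps_0r)$, then $|s'-s|\le2r$ and $|(s'-s)\cdot e|\le3\eps_0r$. Apply \eqref{eq:decay} in a coordinate with $|e_i|\ge d^{-1/2}$, and then Fubini's theorem. This shows that the set of such $s'$ has measure at most
\[
C\eps_0^\alpha\,\nu^d(s+[-4r,4r]^d)\le C\eps_0^\alpha\,\Psi\nu^d(B(x,10dr)).
\]
If $C\eps_0^\alpha\le\theta/2$, then after a fixed dilation Proposition \ref{prop:A} applies with $N=1/\eps_0$ and $\gamma=1$. This proves the claim.

It suffices to treat $\sigma=\Gamma(\nu|_J)$ for short compact intervals $J\subset I$. Let $\Theta(s)=\sum_{i=1}^d\Gamma(s_i)$, so that $\sigma^{*d}=\Theta(\nu^d|_{J^d})$. Taking divided differences of the columns of $D\Theta$ shows that, for $J$ short enough,
\[
|\det D\Theta(s)|\ge c\prod_{i<j}|s_i-s_j|\qquad(s\in J^d).
\]
For $k\ge0$ let $\Omega_k=\{s\in J^d:2^{-k-1}<\min_{i<j}|s_i-s_j|\le2^{-k}\}$. By \eqref{eq:decay}, these sets cover $\nu^d$-almost all of $J^d$, and $\nu^d(\Omega_k)\le C2^{-\alpha k}$.

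Cover $\Omega_k$ by $C2^{kd^3}$ closed cubes $Q\subset J^d$ of side at most $c2^{-kd^2}$, each containing a point $s_Q\in\Omega_k$. If $c$ is small, then $D\Theta(s_Q)^{-1}\Theta-\mathrm{id}$ is $\eps_0$-Lipschitz on $Q$. It extends to $\R^d$ with the same constant, by composing with the nearest point projection onto $Q$. So $\Theta(\nu^d|_Q)$ is dominated by the image under $D\Theta(s_Q)$ of a measure covered by the claim. It follows that convolution with $\Theta(\nu^d|_{\Omega_k})$ has $L^{p_0}\to L^2$ norm at most $C2^{Ck}$. Its $L^2\to L^2$ norm is at most $C2^{-\alpha k}$. Interpolating and summing over $k$, we find that $\sigma^{*d}$ maps $L^{p_1}$ to $L^2$ for some $p_1<2$.

The passage from $\sigma^{*d}$ to $\sigma$ is classical (compare \cite{Ha}). The multipliers $|\widehat\sigma|^{dz}$ are uniformly bounded on $L^2$ for $\operatorname{Re}z=0$, and from $L^{p_1}$ to $L^2$ for $\operatorname{Re}z=1$. Stein's interpolation theorem at $z=1/d$ completes the proof.
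\end{proof}

\section{Applications to additive energy and sumsets}\label{sec:energy}

The idea behind Theorem \ref{thm:energy} is as follows. If $K$ is small, then at most scales $\nu$ looks like Haar measure on a closed subgroup. Along a run of such scales the local dimension can only increase with the scale, and Ahlfors regularity limits how long this can go on.

For $\sigma\in\PP(\R^d)$ and $j\in\Z$ define a pseudometric by
\[
\varrho_j(x,x')^2=\int_{2^{-j}}^{2^{1-j}}\|F^\sigma_{x,t}-F^\sigma_{x',t}\|^2\,\frac{dt}t.
\]
By \eqref{eq:harnack}, $\varrho_j(x,x')\le C2^j|x-x'|$. We say that $j$ is \emph{$\eps$-bad at $x$} if
\[
\sigma\{x'\in B(x,2^{-j-2}):\varrho_j(x,x')>\eps\}>\eps\,\sigma(B(x,\sqrt d\,2^{-j})).
\]
Put $V_j(x)=\log(2^{-jd}u_\sigma(x,2^{-j}))$ and $\beta=\dist(\alpha,\Z)/2$.

\begin{lemma}\label{lem:compact}
There are $L,R\in\N$, depending only on $\alpha$ and $d$, with the following property. Write $s_j=(V_{j-L}(x)-V_j(x))/L$. If no $i$ with $|i-j|\le R$ is $(1/R)$-bad at $x$, and $s_j\ge\alpha-\beta$, then $s_{j-L}\ge\alpha+\beta$.
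\end{lemma}

\begin{proof}
Fix $L>2C_3/\beta$, where $C_3=C_3(d)$ appears below. Suppose that there is a counterexample $\sigma_R$ for every $R$. Translate, dilate and multiply it by a constant so that $x=0$, $j=0$ and $u_{\sigma_R}(0,1)=1$. The measures $P\,d\sigma_R$ are then probability measures on the one-point compactification of $\R^d$. Along a subsequence, $\sigma_R\to\sigma$ vaguely, and $u_{\sigma_R}\to u=c_0t+u_\sigma$ locally uniformly with all derivatives, for some $c_0\ge0$. By dominated convergence and the Lipschitz bound, each $\varrho_i$ converges locally uniformly to the pseudometric defined in the same way from $u$.

Let $x'\in\spt\sigma$ and choose $i$ with $|x'|<2^{-i-2}$. The masses $\sigma_R(B(0,\sqrt d\,2^{-i}))$ are bounded, and $i$ is not $(1/R)$-bad for large $R$. Hence $\varrho_i(0,x')=0$ in the limit. So $u(z+x',t)/u(z,t)$ is constant for $2^{-i}<t<2^{1-i}$, and thus everywhere by analyticity. The constant is $1$, since $u(\cdot,1)$ grows at most polynomially. Letting $t\to0$, we see that $\sigma$ is invariant under translation by every point of its support. So $\sigma$ is either zero or a Haar measure on a closed subgroup of $\R^d$.

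Such a subgroup is the orthogonal sum of a subspace, of dimension $k$ say, and a discrete group, with successive minima $\lambda_i$. By the standard lattice point count, $\sigma(B(0,t))$ is comparable to a fixed multiple of $t^k\prod_i\max(1,t/\lambda_i)$, with constants depending only on $d$. The total degree is at most $d$, so
\[
t^du_\sigma(0,t)\asymp\sum_{i\ge0}2^{-(d+1)i}\sigma(B(0,2^it))\asymp\sigma(B(0,t)).
\]
Taking into account the term $c_0t^{d+1}$, the function $v\mapsto\log(2^{vd}u(0,2^v))$ is in all cases within $C_3(d)$ of a convex piecewise linear function $\varphi$ with integer slopes.

In the limit we have $s_0\ge\alpha-\beta$ and $s_{-L}\le\alpha+\beta$. The first inequality gives $(\varphi(L)-\varphi(0))/L>\lfloor\alpha\rfloor$. So $\varphi$ has slope at least $\lceil\alpha\rceil$ on $[L,\infty)$. Then $s_{-L}\ge\lceil\alpha\rceil-2C_3/L>\alpha+\beta$, a contradiction.
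\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Constants may now depend on $\alpha$ and $d$. Fix $m$ and let $\sigma=\nu_m\,dx$. Consider the coupling for the measure $\sigma$, with $f=\nu_m$ and $g=(\nu_m*\nu_m)^{q-1}$. Its law is symmetric in $X$ and $Y$. As in \eqref{eq:KR},
\begin{equation}\label{eq:Kup}
K\le q\big(R_m(\nu_m*\nu_m)-R_m(\nu_m)\big)\le q\big(R_m((\nu*\nu)_m)-\alpha m\big)+O(1),
\end{equation}
where the $O(1)$ term is bounded independently of $m$. It is therefore enough to prove that $K\ge cm/\log(2A)-C$.

We first bound the number of bad scales from above. Let $\widetilde W(t)=\E\|F^\sigma_{X,t}-F^Y_{Y,t}\|^2$. By symmetry, $\E\|F^X_{X,t}-F^Z_{Z,t}\|^2=W(t)$. Hence
\[
\widetilde W(t)\le3\,\E\|F^\sigma_{X,t}-F^X_{X,t}\|^2+6W(t),
\]
and Lemma \ref{lem:fisher} gives $\int_0^\infty\widetilde W\,dt/t\le CK$.

Let $\eps=1/R$, with $R$ from Lemma \ref{lem:compact}. Choose $n\le C$ so that cubes of level $j+n$ have $\varrho_j$-diameter at most $\eps/2$. Suppose that $j\ge0$ is $\eps$-bad at $x$ and that $x$ is $j$-central. Let $Q=Q_j(x)$, and let $U$ be the union of its subcubes of level $j+n$ that meet $\{\varrho_j(x,\cdot)>\eps\}$. By \eqref{eq:hell} and Chebyshev's inequality,
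\[
\eps\le\sigma_Q(U)\le8\eps^{-2}\int\varrho_j(x,x')^2\,d\lambda_Q(x')+2\kappa_{j,j+n}.
\]
Put $x=X$ and take expectations. Comparing both $F^\sigma_{x,t}$ and $F^\sigma_{x',t}$ with $F^Y_{Y,t}$, as in Lemma \ref{lem:key}, we get
\[
2^{-d}\eps\,\mathbb P(j\text{ is $\eps$-bad at }X)\le32\eps^{-2}\int_{2^{-j}}^{2^{1-j}}\widetilde W\,\frac{dt}t+2\,\E\kappa_{j,j+n}.
\]
By \eqref{eq:chain}, the expected number of $j\ge0$ that are $\eps$-bad at $X$ is at most $CK$.

For the lower bound, fix $x\in\spt\sigma$. Ahlfors regularity gives $\sigma(B(x,r))\le CAr^\alpha$ for $r\ge2^{-m}$, and $\sigma(B(x,3\sqrt d\,r))\ge A^{-1}r^\alpha$ for $2^{-m}\le r\le1$. Summing over dyadic annuli,
\[
|V_j(x)+\alpha j|\le\log A+C\qquad(0\le j\le m).
\]
So there is $T\le C\log(2A)$ such that the average of $s_j,s_{j-L},\dots,s_{j-(T-1)L}$ differs from $\alpha$ by less than $\beta$ whenever $TL\le j\le m$.

Suppose that $[j-2TL-R,j+R]\subset[0,m]$ contains no scale that is $\eps$-bad at $x$. One of $s_j,\dots,s_{j-(T-1)L}$ is at least $\alpha-\beta$. By repeated use of Lemma \ref{lem:compact}, all of $s_{j-TL},\dots,s_{j-(2T-1)L}$ are at least $\alpha+\beta$. This contradicts the choice of $T$. Hence every $x\in\spt\sigma$ has at least $cm/\log(2A)-1$ bad scales in $[0,m]$. Comparing the two bounds gives $K\ge cm/\log(2A)-C$, and the theorem follows from \eqref{eq:Kup}.
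\end{proof}

\begin{corollary}
Let $\nu$ be as in Theorem \ref{thm:energy} and let $F=\spt\nu$. There is $c=c(\alpha,d)>0$ such that, for all small $r$,
\[
\nu^4\{(x_1,\dots,x_4):|x_1+x_2-x_3-x_4|\le r\}\le r^{\alpha+c/\log(2A)}.
\]
Moreover, the lower box dimension of $F+F$ is at least $\alpha+c/\log(2A)$.
\end{corollary}

\begin{proof}
The left side is comparable to $\sum_{Q\in\DD_m}(\nu*\nu)(Q)^2$ for $2^{-m}\asymp r$, so the first claim is the case $q=2$ of Theorem \ref{thm:energy}. The second follows by Cauchy--Schwarz.
\end{proof}

\end{document}
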